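\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cE}{{\mathcal E}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{Property $A$ and quadratic dimension growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 54F45; Secondary 20F69, 51F30, 05C15}
\keywords{coarse metric space, dimension growth, Yu's property $A$}

\begin{document}
\begin{abstract}
We prove that a finitely generated group, or a graph of bounded degree, has Yu's property $A$
if and only if its dimension growth is subexponential, and that in this case the growth is at most
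quadratic. The exponent $2$ is optimal.
\end{abstract}
\maketitle

Throughout, $X$ is a metric space of bounded geometry: its closed balls satisfy
$v(\lambda):=\sup_x|B(x,\lambda)|<\infty$ for every $\lambda$.
Such a space has Yu's property $A$ if for all $\lambda,\varepsilon>0$ there are $S>0$ and
probability measures $\zeta_x\in\ell_1(X)$, $x\in X$, such that
\begin{enumerate}
\item $\supp\zeta_x\subset B(x,S)$ for every $x$,
\item $\|\zeta_x-\zeta_y\|_1\le\varepsilon$ whenever $d(x,y)\le\lambda$.
\end{enumerate}
Two functions measure the dimension of $X$ at the scale $\lambda$.
The asymptotic dimension function $\ad_X(\lambda)$ of \cite{dr} is the least $m$ for which $X$ has a
uniformly bounded cover of multiplicity at most $m+1$ such that every set of diameter at most $\lambda$
lies in one of its members. For the second, join two points of a subset $A\subset X$ when their distance is
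at most $\lambda$, and call the connected components the \emph{$\lambda$-clusters} of $A$.
The dimension growth function $d_X(\lambda)$ of \cite{ds} is the least $m$ for which $X$ is the union of
$m+1$ sets with uniformly bounded $\lambda$-clusters. Passing to the $\lambda/2$-neighborhoods of the
clusters shows that $\ad_X(\lambda/2)\le d_X(\lambda)$.
Ozawa \cite{oz} proved that $X$ has property $A$ if $\ad_X$ grows subexponentially.
We prove a strong converse.

\begin{theorem}\label{thm}
For every $\varepsilon\in(0,1)$ there is a constant $C_\varepsilon$ with the following property.
If $X$ has bounded geometry and property $A$, then for every $\lambda>0$ there are subsets
$A_1,\dots,A_T\subset X$, with
\[
1\le T\le C_\varepsilon\log^2(v(\lambda)+2),
\]
whose $\lambda$-clusters are uniformly bounded and such that every point of $X$ belongs to at least
$(1-\varepsilon)T$ of them. In particular,
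\[
\ad_X(\lambda/2)\le d_X(\lambda)\le C_{1/2}\log^2(v(\lambda)+2).
\]
\end{theorem}

Together with Ozawa's argument, this gives a dichotomy.

\begin{corollary}\label{cor}
Let $X$ be a finitely generated group or a connected graph of bounded degree.
If $X$ has property $A$, then $\ad_X(\lambda)$ and $d_X(\lambda)$ are $O(\lambda^2)$.
If it does not, then there is $c>0$ such that both are at least $e^{c\lambda}$ for all large $\lambda$.
\end{corollary}

The exponent $2$ cannot be lowered, even for solvable groups.

\begin{theorem}\label{sharp}
Let $\Gamma$ be one of the groups $\IZ\wr(\IZ\wr\IZ)$ and $\IZ\wr F_2$, or Thompson's group $F$.
There is $c>0$ such that the following hold for all large $\lambda$.
\begin{enumerate}
\item\label{s1} If $A_1,\dots,A_T\subset\Gamma$ have uniformly bounded $\lambda$-clusters and every point belongs to
at least $T/2>0$ of them, then $T\geq c\lambda^2$.
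\item\label{s2} One has $\ad_\Gamma(\lambda)\geq c\lambda^2/\log\lambda$.
\end{enumerate}
\end{theorem}

The two wreath products have property $A$, being extensions of groups with property $A$ (see \cite{willett}).
So the bound on $T$ in Theorem~\ref{thm} is optimal up to a constant factor for $\varepsilon\le1/2$,
and the quadratic bound in Corollary~\ref{cor} is optimal up to a factor $\log\lambda$.

Corollary~\ref{cor} answers affirmatively the question of Dranishnikov and Sapir \cite[Question 2.13]{ds} whether
property $A$ is equivalent to subexponential dimension growth for groups and graphs of bounded degree.
Greb\'{\i}k, Marks, Rozho\v{n} and Shinko \cite{gmrs} recently recorded that the question was open for amenable groups,
and even for $\IZ\wr(\IZ\wr\IZ)$. The corollary also shows that there are no finitely generated groups of intermediate
dimension growth, which answers a question of Dranishnikov \cite{dr}.
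Oppenheim \cite{opp} and Davila \cite{davila} extended Ozawa's theorem by finding conditions which lie
between subexponential dimension growth and property $A$. For finitely generated groups, both conditions are now seen to be
equivalent to property $A$, and the conjecture in \cite{davila} that $\IZ\wr F_2$ has exponential dimension growth is false.
Finally, Theorem~\ref{thm} gives $d_{\IZ^k}(2)=O(\log^2k)$ for the $\ell_1$-metric, whereas
\cite[Question 3.9]{ds} asks whether this number is at least a positive power of $k$.

Property $A$ readily gives the sets in Theorem~\ref{thm} with no control on their number. We will halve that number
repeatedly, by merging the sets in pairs. Lemma~\ref{key} below, a discrepancy theorem for Lipschitz functions,
tells us how to merge them. Two ideas are borrowed from discrepancy theory: halving with summable errors
(see \cite{spencer}), and finding a good perturbation in a subspace of small codimension, where the second
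derivative of a potential is controlled by a trace (see \cite{lm,pv}). Our potential is a Perron--Frobenius eigenvalue,
which is what makes the bounds independent of the size of the space.

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. In the two lemmas, $Y$ is the vertex set of a
finite graph, and $x\sim y$ means that $x$ and $y$ are equal or adjacent. The number $D\geq3$ is such that
each $x$ has at most $D$ vertices $y$ with $x\sim y$.

\begin{lemma}\label{key}
Let $\alpha_{x,k,i}\in[-1,1]$ be given for $x\in Y$, $k\geq1$ and $1\le i\le N$. For $t\in\IR^N$, put
\[
w_{x,k}(t)=\frac1N\sum_{i=1}^N\alpha_{x,k,i}\cos(kt_i)
\quad\mbox{and}\quad
u_x(t)=\sum_{k=1}^\infty k^{-4}w_{x,k}(t)^2 .
\]
Then there is $s\colon Y\to[0,\pi]^N$ such that, for all $x\sim y$ and all $i$,
\[
(s_i(x)-s_i(y))^2+u_x(s(x))+u_y(s(y))\lesssim\Bigl(\frac{\log^2(DN)}{N}\Bigr)^{1/6}.
\]
\end{lemma}

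\begin{proof}
Put $L=\log(DN)\geq1$. We may assume that the graph is connected. Since the left hand side is always at most
$\pi^2+4$, we may also assume that $N\geq\max\{4,L^2\}$. Set
\[
\kappa=(L^2/N)^{1/6},\qquad p=L/\kappa,\qquad\mu=N^{-1/2}.
\]
Then $p\geq1$ and $1/N\le\mu\le p\mu=\kappa^2\le1$.

We have $|w_{x,k}|\le1$ and $|\partial_iw_{x,k}|\le k/N$. The Hessian of $w_{x,k}$ is diagonal, with entries of
modulus at most $k^2/N$ and with trace $\Delta w_{x,k}=-k^2w_{x,k}$. Since $\sum_kk^{-2}<2$,
the function $u_x$ is of class $C^2$, and it and its Hessian $u_x''$ satisfy
\begin{equation}\label{u}
0\le u_x\le2,\qquad|\partial_iu_x|\lesssim\frac{\sqrt{u_x}}{N},\qquad
u_x''\geq-\frac4N,\qquad\Delta u_x\le\frac4N-2u_x .
\end{equation}

\emph{The choice of $s$.}
Let $\Omega=\{(x,y,j):x\sim y,\ 1\le j\le N\}$. For $b\colon Y\to\IR$ and $g\colon Y\to\IR^N$, define functions
on $\Omega$ by
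\[
\nabla b=b(x)-b(y)\quad\mbox{and}\quad\nabla g=g_j(x)-g_j(y).
\]
To $s\colon Y\to\IR^N$ we associate the function $V_s$ on $\Omega$ and the symmetric matrix $M_s$ given by
\[
V_s=(\nabla s)^2+u_x(s(x))+u_y(s(y)),\qquad M_s(x,y)=\sum_{j=1}^Ne^{pV_s(x,y,j)}
\]
for $x\sim y$, and $M_s(x,y)=0$ otherwise. By the Perron--Frobenius theorem, $\rho(s)=\|M_s\|$ is a simple
eigenvalue with a positive eigenvector. In particular, it is a $C^2$ function of $s$.
Replacing each $s_i(x)$ by its distance to $2\pi\IZ$ does not change $u_x(s(x))$ and does not increase $|\nabla s|$.
Hence $\rho$ attains its minimum over all maps $Y\to\IR^N$ at some $s$ with values in $[0,\pi]^N$.
We fix this $s$ and drop it from the notation. Thus $u_x$ and its derivatives are evaluated at $s(x)$ from now on.
Since $e^{pV}\le\rho$ everywhere on $\Omega$, it suffices to prove that
\begin{equation}\label{goal}
\log\rho\lesssim p\kappa .
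\end{equation}

Let $\psi>0$ be the unit vector with $M\psi=\rho\psi$, and let $\IE$ be the expectation for the probability measure
\[
\IP(x,y,j)=\rho^{-1}\psi(x)\psi(y)e^{pV(x,y,j)}
\]
on $\Omega$. This measure is symmetric in $x$ and $y$, and the law of $x$ is $\psi^2$.
On the Hilbert space $H=\ell_2(Y,\psi^2)$, consider the operator $\Lambda b=b-(\rho\psi)^{-1}M(\psi b)$.
It is self-adjoint and positive, its kernel consists of the constants, and
\[
\cE(b):=\langle\Lambda b,b\rangle=\sum_{i=1}^N\cE_i(b),\quad\mbox{where}\quad
\cE_i(b)=\tfrac12\IE\bigl[1_{j=i}(\nabla b)^2\bigr].
\]

For $g\colon Y\to\IR^N$, the derivative of $V_{s+\tau g}$ at $\tau=0$ is
\[
F_g=2\,\nabla s\,\nabla g+\sum_i\bigl(g_i(x)\,\partial_iu_x+g_i(y)\,\partial_iu_y\bigr).
\]
Let $f_g\in H$ be its conditional expectation given $x$. Recall that a simple top eigenvalue satisfies
$\dot\rho=\psi\cdot\dot M\psi$ and
\[
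\ddot\rho=\psi\cdot\ddot M\psi+2\,\dot M\psi\cdot(\rho-M)^{-1}\dot M\psi
\]
when $\dot\rho=0$, the inverse being taken on $\psi^\perp$. Here $\dot M\psi=p\rho\psi f_g$.
So the conditions $\dot\rho=0$ and $\ddot\rho\geq0$ for a minimum read
\begin{gather}
\IE F_g=0,\label{first}\\
2\IE(\nabla g)^2+2\IE\,u_x''(g(x),g(x))+p\IE F_g^2+2p\langle\Lambda^{-1}f_g,f_g\rangle\geq0.\label{second}
\end{gather}

\emph{The first variation.}
We claim that the following inequality of Caccioppoli type holds for every $c\in H$ and every $i$:
\begin{equation}\label{cacc}
I_i(c):=\IE\bigl[1_{j=i}\,c(x)^2(\nabla s)^2\bigr]\lesssim\cE_i(c)+\IE\bigl[c(x)^2|\partial_iu_x|\bigr].
\end{equation}
Let $e_1,\dots,e_N$ be the standard basis of $\IR^N$. Applying \eqref{first} to $g=c^2s_ie_i$, we get
\[
\IE\bigl[1_{j=i}\nabla s_i\,\nabla(c^2s_i)\bigr]=-\IE\bigl[c(x)^2s_i(x)\,\partial_iu_x\bigr].
\]
If a bar denotes the average of the values at $x$ and $y$, then
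$\nabla(c^2s_i)=\overline{c^2}\,\nabla s_i+2\,\overline{s_i}\,\overline{c}\,\nabla c$ and
$\overline{c}^{\,2}\le\overline{c^2}$. By symmetry, $I_i(c)=\IE[1_{j=i}\overline{c^2}(\nabla s)^2]$.
As $0\le s_i\le\pi$, the Cauchy--Schwarz inequality gives
\[
I_i(c)\le2\pi\,I_i(c)^{1/2}\,(2\cE_i(c))^{1/2}+\pi\IE\bigl[c(x)^2|\partial_iu_x|\bigr],
\]
and \eqref{cacc} follows. By \eqref{u} and $1/N\le\mu$, we have in particular
\begin{equation}\label{cacc2}
I_i(c)\lesssim\langle(\Lambda+\mu)c,c\rangle .
\end{equation}

\emph{The second variation.}
Let $H_0\subset H$ be spanned by the eigenvectors of $\Lambda$ with eigenvalue at most $\mu$.
It contains the constants, so its dimension $r$ is positive. Take an orthonormal basis $b_1,\dots,b_r$ of $H_0$ and put
$\theta=(\sum_lb_l^2)^{1/2}$. Then
\begin{equation}\label{theta}
\|\theta\|^2=r\quad\mbox{and}\quad\cE(\theta)\le\sum_l\cE(b_l)\le\mu r .
\end{equation}
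The space $H_0^N$ of maps $g$ with all coordinates in $H_0$ has the orthonormal basis $\{b_le_i\}$.
We consider two quadratic forms on it:
\begin{align*}
Q(g)&=2\IE(\nabla g)^2+p\IE F_g^2+4p\langle(\Lambda+\mu)^{-1}f_g,f_g\rangle\geq0,\\
R(g)&=2\IE\,u_x''(g(x),g(x))\geq-\frac8N\|g\|^2 .
\end{align*}
By \eqref{u}, one has
\begin{equation}\label{trR}
\Tr R=2\IE\bigl[\theta(x)^2\Delta u_x\bigr]\le\frac{8r}{N}-4\IE\bigl[\theta(x)^2u_x\bigr].
\end{equation}
To estimate $\Tr Q$, let $g=be_i$ with $\|b\|=1$. Then $\IE(\nabla g)^2=2\cE_i(b)$ and
\[
|F_g|\lesssim1_{j=i}|\nabla s|\,|\nabla b|+\frac{|b(x)|+|b(y)|}{N}.
\]
Hence $\IE F_g^2\lesssim\cE_i(b)+N^{-2}$. Moreover, by \eqref{cacc2}, every $c\in H$ satisfies
\begin{align*}
\langle f_g,c\rangle^2=\bigl(\IE[F_g\,c(x)]\bigr)^2
&\lesssim\cE_i(b)\,I_i(c)+\frac{\|c\|^2}{N^2}\\
&\lesssim\Bigl(\cE_i(b)+\frac1{\mu N^2}\Bigr)\langle(\Lambda+\mu)c,c\rangle .
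\end{align*}
Taking $c=(\Lambda+\mu)^{-1}f_g$ bounds the last term of $Q(g)$, and altogether
$Q(be_i)\lesssim p\,(\cE_i(b)+\mu^{-1}N^{-2})$. Summing over the basis, we obtain
\begin{equation}\label{trQ}
\Tr Q\lesssim p\Bigl(\mu r+\frac{r}{\mu N}\Bigr)=2\kappa^2r .
\end{equation}

Now let $W=\{g\in H_0^N:f_g\perp H_0\}$. The space $H_0^N$ has dimension $Nr$, while the codimension of $W$ is at most $r$.
Since $\Lambda^{-1}\le2(\Lambda+\mu)^{-1}$ on $H_0^\perp$, the inequality \eqref{second} shows that $Q+R\geq0$ on $W$.
On the orthogonal complement of $W$, the trace of $Q+R$ is at least $-8r/N$. Therefore $\Tr Q+\Tr R\geq-8r/N$,
and \eqref{trR} and \eqref{trQ} yield
\begin{equation}\label{small}
\IE\bigl[\theta(x)^2u_x\bigr]\lesssim\kappa^2r .
\end{equation}

\emph{The bound on $\rho$.}
Sum \eqref{cacc} over $i$, with $c=\theta$. By \eqref{u}, \eqref{theta} and \eqref{small},
\[
\IE\bigl[\theta(x)^2(\nabla s)^2\bigr]\lesssim\cE(\theta)+\IE\bigl[\theta(x)^2\sqrt{u_x}\,\bigr]\lesssim\kappa r .
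\]
Using symmetry, the Cauchy--Schwarz inequality and $u_x\le2$, we deduce that
\[
\IE[\theta(x)\theta(y)V]\le\IE\bigl[\theta(x)^2(\nabla s)^2\bigr]
+2\bigl(r\,\IE[\theta(x)^2u_x^2]\bigr)^{1/2}\lesssim\kappa r .
\]
Put $Z=\IE[\theta(x)\theta(y)]=r-\cE(\theta)\geq r/2$, and let $\IE'$ be the expectation for the probability measure
$Z^{-1}\theta(x)\theta(y)\IP$. Then $\IE'V\lesssim\kappa$. By Jensen's inequality and the bound on the degree,
\[
e^{-p\IE'V}\le\IE'e^{-pV}=\frac{N}{\rho Z}\sum_{x\sim y}\theta(x)\psi(x)\,\theta(y)\psi(y)
\le\frac{DNr}{\rho Z}\le\frac{2DN}{\rho}.
\]
Thus $\log\rho\le\log2+L+p\IE'V$. Since $L=p\kappa$, this proves \eqref{goal}.
\end{proof}

\begin{lemma}\label{half}
For any subsets $A_1,\dots,A_N,B_1,\dots,B_N$ of $Y$, there are $A_i'\subset A_i$ and $B_i'\subset B_i$ such that
$x\not\sim y$ whenever $x\in A_i'$ and $y\in B_i'$, and such that
\[
\frac1N\sum_{i=1}^N1_{A_i'\cup B_i'}\geq\frac1{2N}\sum_{i=1}^N(1_{A_i}+1_{B_i})
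-C\Bigl(\frac{\log^2(DN)}{N}\Bigr)^{1/36}
\]
everywhere on $Y$. Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{key} to $\alpha_{x,k,i}=\frac12(1_{A_i}(x)+(-1)^k1_{B_i}(x))$, and write the bound it provides, including its
constant, as $\delta^6$. We have to make the loss $\lesssim\delta$, so we may assume that $\delta\le1/2$. Put
\[
A_i'=\{x\in A_i:s_i(x)<\tfrac\pi2-\delta\},\qquad B_i'=\{x\in B_i:s_i(x)>\tfrac\pi2+\delta\}.
\]
The first requirement holds because $|s_i(x)-s_i(y)|\le\delta^3$ for $x\sim y$.
Choose a smooth, even, $2\pi$-periodic function $h\colon\IR\to[0,1]$ which equals $1$ on $[0,\frac\pi2-2\delta]$,
vanishes on $[\frac\pi2-\delta,\pi]$, and satisfies $|h''|\lesssim\delta^{-2}$.
In its Fourier expansion $h(t)=\sum_{k\geq0}c_k\cos(kt)$, one has $c_0\geq\frac12-\delta$ and
$\sum_kk^4c_k^2\lesssim\delta^{-4}$. For every $x\in Y$,
\begin{align*}
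\frac1N\sum_i1_{A_i'\cup B_i'}(x)
&\geq\frac1N\sum_i\bigl(1_{A_i}(x)\,h(s_i(x))+1_{B_i}(x)\,h(\pi-s_i(x))\bigr)\\
&=\frac{c_0}N\sum_i\bigl(1_{A_i}(x)+1_{B_i}(x)\bigr)+2\sum_{k\geq1}c_kw_{x,k}(s(x)).
\end{align*}
By the Cauchy--Schwarz inequality, the modulus of the last sum is $\lesssim\delta^{-2}u_x(s(x))^{1/2}\le\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Put $D=v(\lambda)+2$. Take $S$ and $\zeta$ from property $A$, with $\|\zeta_x-\zeta_y\|_1\le\varepsilon/(3D)$
for $d(x,y)\le\lambda$. Call a set \emph{good} if its $\lambda$-clusters have diameter at most $2S$.
Fix a finite subset $Y\subset X$, and make it a graph by letting $x\sim y$ when $d(x,y)\le\lambda$.

We first produce a random good subset of $Y$, by the rounding method of Kleinberg and Tardos \cite{kt}.
Let $(z_l,t_l)_{l\geq1}$ be independent uniform points of $(\bigcup_{x\in Y}\supp\zeta_x)\times[0,1]$.
For $x\in Y$, put $\varphi(x)=z_l$, where $l$ is the least index with $t_l<\zeta_x(z_l)$. Then $d(x,\varphi(x))\le S$.
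Looking at the first point which falls under the graph of $\max\{\zeta_x,\zeta_y\}$, one sees that
$\varphi(x)\neq\varphi(y)$ has probability at most $\|\zeta_x-\zeta_y\|_1$. The set
\[
A=\{x\in Y:\varphi(y)=\varphi(x)\mbox{ for all }y\sim x\}
\]
is good, since $\varphi$ is constant on each of its clusters, and it contains any given point of $Y$ with probability at least
$1-\varepsilon/3$. By the law of large numbers, for every large $q$ there is a list of $2^q$ good subsets of $Y$
such that each point of $Y$ belongs to a proportion at least $1-2\varepsilon/3$ of them.

Let $T$ be the least power of $2$ with $T\geq K\log^2D$, where $K\geq1$ is to be chosen, and take $2^q\geq T$.
If the sets $A_i$ and $B_i$ in Lemma~\ref{half} are good, then so is $A_i'\cup B_i'$, because each of its clusters lies in $A_i'$
or in $B_i'$. We may therefore halve the list until it has $T$ terms.
At each point of $Y$, the proportion decreases in total by at most
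\[
C\sum_{m\geq0}\Bigl(\frac{\log^2(2^mDT)}{2^mT}\Bigr)^{1/36}
\lesssim\Bigl(\frac{\log(DT)}{\sqrt T}\Bigr)^{1/18}
\le\Bigl(\frac1{\sqrt K}+\frac{\log T}{\sqrt T}\Bigr)^{1/18}.
\]
Since $T\geq K$, this loss is less than $\varepsilon/3$ for a suitable $K$ depending only on $\varepsilon$.

Thus every finite $Y\subset X$ has good subsets $A_1,\dots,A_T$ which cover each of its points at least $(1-\varepsilon)T$ times.
Neither $T$ nor $S$ depends on $Y$, and a set is good if and only if all its finite subsets are.
By compactness of $(\{0,1\}^X)^T$, the same holds for $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $\log v(\lambda)=O(\lambda)$, the first assertion follows from Theorem~\ref{thm}.
For the second, we quote the estimate proved in \cite{oz}: for every $n$ there are probability measures $\zeta^n_x$,
supported within a uniformly bounded distance from $x$, such that
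\[
\|\zeta^n_x-\zeta^n_y\|_1\le2\bigl(1-(\ad_X(6n)+1)^{-2R/n}\bigr)
\]
whenever $d(x,y)\le R$ for a positive integer $R<n$. As $\ad_X$ is nondecreasing, failure of property $A$ forces
$\liminf_{\lambda\to\infty}\lambda^{-1}\log(\ad_X(\lambda)+1)>0$. It remains to recall that $d_X(\lambda)\geq\ad_X(\lambda/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
All we need about $\Gamma$ is that it contains elements $a,b,z$ such that, for every $k\geq0$, the $2^k$ conjugates
$wzw^{-1}$ by the positive words $w$ of length $k$ in $a,b$ form a basis of a free abelian group.
In the wreath products, let $z$ generate the lamp at the identity and let $a,b$ generate a free subsemigroup of the acting group.
In $F$, let $z\neq1$ be supported in a dyadic interval $J\subset(0,1)$, and let $a,b$ map $J$ onto disjoint subintervals of $J$.
(Subgroups of this kind are used in \cite{ds} to bound the dimension growth under a restriction on the diameters.)
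A change of generators only affects $c$, so we use a left-invariant word metric in which $a,b,z$ are generators.

Put $n=2^k$ and let $\iota_k\colon\IZ^n\to\Gamma$ be the embedding given by the above basis.
For $t\in\IR^n$, let $\xi\in\IZ^n$ be the random vector with independent coordinates
$\xi_w\in\{\lfloor t_w\rfloor,\lfloor t_w\rfloor+1\}$ of mean $t_w$, and let $\nu_t$ be the law of $\iota_k(\xi)$.
These finitely supported measures depend continuously on $t$. We claim that
\begin{equation}\label{conc}
\nu_t(A)\,\nu_t(B)\le\exp\Bigl(-\frac{d(A,B)^2}{100n}\Bigr)\quad\mbox{for all nonempty }A,B\subset\Gamma .
\end{equation}

Say that a random variable $U$ is $\sigma$-subgaussian if $\IE e^{\tau(U-\IE U)}\le e^{\sigma^2\tau^2/2}$ for all $\tau\in\IR$.
A variable with values in an interval of length $2$ is $1$-subgaussian, and by H\"older's inequality the parameter $\sigma$ is subadditive.
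We show by induction that $f(\iota_k(\xi))$ is $\sigma_k$-subgaussian for every $1$-Lipschitz function $f$ on $\Gamma$, where
$\sigma_0=1$ and $\sigma_k=\sqrt2(\sigma_{k-1}+1)$. The case $k=0$ is clear. For $k\geq1$, write $\xi=(\xi',\xi'')$, so that
\[
\iota_k(\xi)=\bigl(a\,\iota_{k-1}(\xi')\,a^{-1}\bigr)\bigl(b\,\iota_{k-1}(\xi'')\,b^{-1}\bigr).
\]
For fixed $\xi'$, the variable $f(\iota_k(\xi))$ differs by at most $1$ from $f(\gamma\,\iota_{k-1}(\xi''))$, where
$\gamma=a\,\iota_{k-1}(\xi')\,a^{-1}b$ is fixed. So it is $(\sigma_{k-1}+1)$-subgaussian as a function of $\xi''$.
The two factors commute, so the same is true in $\xi'$ for fixed $\xi''$. By Jensen's inequality, it is then also true of
$\IE[f(\iota_k(\xi))\mid\xi']$. Integrating first in $\xi''$ and then in $\xi'$ completes the induction.
Solving the recursion gives $\sigma_k\le5\sqrt n$. For $f=d(\,\cdot\,,A)$ and $\tau\geq0$, it follows that
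\[
\nu_t(A)\,\nu_t(B)\,e^{\tau d(A,B)}\le\int e^{-\tau f}\,d\nu_t\int e^{\tau f}\,d\nu_t\le e^{25n\tau^2},
\]
and $\tau=d(A,B)/(50n)$ gives \eqref{conc}.

Next, suppose that $\cU$ is a uniformly bounded family of subsets of $\Gamma$ of multiplicity at most $m$, and that for
every $t$ some $U\in\cU$ has $\nu_t(U)>\beta$. Since $\iota_k$ is an injective homomorphism, the sets $\iota_k^{-1}(U)$
are uniformly bounded. Hence the sets $\{t:\nu_t(U)>\beta\}$ form a uniformly bounded open cover of $\IR^n$, of multiplicity
at most $m/\beta$. By Lebesgue's covering theorem,
\begin{equation}\label{leb}
n+1\le m/\beta .
\end{equation}

To prove (\ref{s1}), let $n$ be the largest power of $2$ with $500n\le\lambda^2$. For each $t$, some $A_i$ has $\nu_t(A_i)\geq1/2$.
If all its $\lambda$-clusters had measure at most $1/4$, we could group them into two sets of measure at least $1/8$ each.
These sets would be at distance greater than $\lambda$, contrary to \eqref{conc}.
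So \eqref{leb} applies to the family of all clusters, with $\beta=1/4$ and $m=T$. It gives $T\geq n/4$.

To prove (\ref{s2}), let $n$ be the largest power of $2$ with $400n\log(16n)<\lambda^2$.
Let $\cU$ be a uniformly bounded cover of multiplicity $m$ such that every set of diameter at most $\lambda$ lies in a member.
It suffices to show that $m\geq n/2$, so we may assume that $m\le n$. Partition $\Gamma$ into sets $P_U$, $U\in\cU$,
such that $B(\gamma,\lambda/2)\subset U$ for $\gamma\in P_U$.
Suppose that for some $t$ every $U$ has $\nu_t(U)\le1/2$. Select the members of positive measure one by one, in decreasing order of
$\nu_t(P_U)/\nu_t(U)$, until the sum of their measures first reaches $1/4$. This sum is then at most $3/4$.
Let $A$ be the union of the selected $P_U$, and let $B$ be the complement of the union of the selected $U$.
Since $\sum_{U\in\cU}\nu_t(P_U)=1$ and $\sum_{U\in\cU}\nu_t(U)\le m$, the order of selection ensures that $\nu_t(A)\geq1/(4m)$.
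Also $\nu_t(B)\geq1/4$ and $d(A,B)\geq\lambda/2$. This contradicts \eqref{conc} by the choice of $n$.
So \eqref{leb} applies with $\beta=1/2$, and $m\geq n/2$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm} and \cite{oz}, property $A$ is equivalent to subexponential growth of $\ad_X$, and of $d_X$,
as soon as $\log\log(v(\lambda)+2)=o(\lambda)$. This condition cannot be relaxed to $O(\lambda)$,
as an example of the kind given in \cite[Section 7]{gmrs} shows. Let $X$ be the disjoint union of the spaces
$X_n=(n\IZ)^{2^n}$, $n\geq1$, with their $\ell_\infty$-metrics, and put $d(x,y)=\|x\|_\infty+n+n'+\|y\|_\infty$
for $x\in X_n$, $y\in X_{n'}$ and $n\neq n'$. Then $\log\log(v(\lambda)+2)=O(\lambda)$.
At any given scale, $X$ consists of finitely many lattices and of isolated points, so it has property $A$.
But $\ad_X(n)\geq2^n$ by Lebesgue's covering theorem.
\end{remark}

\begin{remark}
Lemma~\ref{half} also merges independent sets into independent sets. So the same halving shows that a finite graph of maximum degree
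$\Delta$ has chromatic number at most $C\log^2(\Delta+3)$, where $C$ depends only on an upper bound for its fractional chromatic number.
\end{remark}

\begin{remark}
We do not know whether the factor $\log\lambda$ in Theorem~\ref{sharp}(\ref{s2}) can be removed, or whether $d_{\IZ^k}(2)$ is bounded.
Our proof relies on a global minimization and on compactness, and it does not settle the Borel version of
Corollary~\ref{cor} conjectured in \cite{gmrs}.
\end{remark}

\begin{thebibliography}{GMRS}
\bibitem[Da]{davila}
T. Davila, \emph{Decomposition complexity growth of finitely generated groups.} arXiv:1902.08561.
\bibitem[Dr]{dr}
A. N. Dranishnikov, \emph{Groups with a polynomial dimension growth.} Geom. Dedicata \textbf{119} (2006), 1--15.
\bibitem[DS]{ds}
A. Dranishnikov and M. Sapir, \emph{On the dimension growth of groups.} Corrected and expanded version, arXiv:1008.3868v4.
\bibitem[GMRS]{gmrs}
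J. Greb\'{\i}k, A. S. Marks, V. Rozho\v{n} and F. Shinko, \emph{Borel dimension growth and hyperfiniteness.} arXiv:2608.22565.
\bibitem[KT]{kt}
J. Kleinberg and \'E. Tardos, \emph{Approximation algorithms for classification problems with pairwise relationships:
metric labeling and Markov random fields.} J. ACM \textbf{49} (2002), 616--639.
\bibitem[LM]{lm}
S. Lovett and R. Meka, \emph{Constructive discrepancy minimization by walking on the edges.}
SIAM J. Comput. \textbf{44} (2015), 1573--1582.
\bibitem[Op]{opp}
I. Oppenheim, \emph{An intermediate quasi-isometric invariant between subexponential asymptotic dimension growth and
Yu's property A.} arXiv:1404.3158.
\bibitem[Oz]{oz}
N. Ozawa, \emph{Metric spaces with subexponential asymptotic dimension growth.}
Internat. J. Algebra Comput. \textbf{22} (2012), no.~2; arXiv:1108.3165.
\bibitem[PV]{pv}
L. Pesenti and A. Vladu, \emph{Discrepancy minimization via regularization.} arXiv:2211.05509.
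\bibitem[Sp]{spencer}
J. Spencer, \emph{Six standard deviations suffice.} Trans. Amer. Math. Soc. \textbf{289} (1985), 679--706.
\bibitem[Wi]{willett}
R. Willett, \emph{Some notes on property A.} Limits of graphs in group theory and computer science, 191--281, EPFL Press, 2009.
\end{thebibliography}
\end{document}
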